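\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Grf}{G^{\mathrm{rf}}}
\newcommand{\Gsof}{G^{\mathrm{sof}}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\cost}{cost}

\title{Linearly stable sofic groups are virtually free}
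\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely presented group is stable in permutations with a linear rate if and only if its largest sofic quotient is virtually free. We also prove that every other finitely presented matrix group has rate at least $\delta\log(1/\delta)$, and determine which systems of equations in permutations can be tested with linear detection probability.
\end{abstract}

\maketitle

\section{Introduction}

The stability rate $\SR(\delta)$ of a finitely presented group measures how far a tuple of permutations can be from satisfying the defining relations, given that it violates them on at most a $\delta$-fraction of the points (precise definitions appear in \S\ref{sec:rates}). The group is stable in permutations if $\SR(\delta)\to0$ as $\delta\to0$, and \emph{linearly stable} if $\SR(\delta)=O(\delta)$. The rate was introduced by Becker and Mosheiff \cite{BM}, who showed that it is at least linear as soon as there is a non-trivial relator. We determine the groups for which this best possible rate is attained.

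\begin{theoremA}\label{thm:main}
A finitely presented group is linearly stable if and only if its largest sofic quotient is virtually free. For all other finitely presented groups $\SR(\delta)/\delta\to\infty$ as $\delta\to0$.
\end{theoremA}

Virtually free groups were shown to be linearly stable by Lazarovich and Levit \cite{LL}, extending the case of finite groups \cite{GR,BM}. The main content of Theorem \ref{thm:main} is the converse.

As far as we know, earlier obstructions to a linear rate concern particular classes of groups. The group $\bbZ^d$ is stable \cite{AP}, but for $d\ge2$ its rate is at least of order $\delta^{1/d}$ \cite{BM}. Infinite sofic groups with property (T) are not stable at all \cite{BL}, and neither is $F_2\times\bbZ$ \cite{Io}. Bradford \cite{Br} constructed finitely generated stable groups whose quantitative behaviour is arbitrarily poor.

For sofic groups, and so for all residually finite groups and all amenable groups, Theorem \ref{thm:main} takes a simpler form.

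\begin{corollary}
A finitely presented sofic group is linearly stable if and only if it is virtually free. In particular, among such groups linear stability is a quasi-isometry invariant and passes to finitely generated subgroups.
\end{corollary}

The divergence in Theorem \ref{thm:main} can be estimated in terms of the sizes of finite quotients, see Theorem \ref{thm:girth bound}. For matrix groups this gives an explicit gap.

\begin{theoremA}\label{thm:gap}
Let $G$ be a finitely presented subgroup of $\mathrm{GL}_d(K)$ for some field $K$. If $G$ is not virtually free then there is a constant $c>0$ such that $\SR(\delta)\ge c\,\delta\log(1/\delta)$ for all sufficiently small $\delta>0$.
\end{theoremA}

Stability has an interpretation in property testing \cite{BM,BLM}. Linear stability says that checking a random relation at a random point rejects each tuple with probability at least proportional to its distance from the solutions. Other testers are sometimes more powerful than this one, and Becker, Lubotzky and Mosheiff \cite{BLM} proposed to classify the systems of relations that are testable by some algorithm. We obtain the classification for testers with one-sided error and linear detection probability. These are defined in \S\ref{sec:testers}.

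\begin{theoremA}\label{thm:testing}
A finitely generated group admits a tester with linear detection probability if and only if its largest residually finite quotient is virtually free.
\end{theoremA}

Throughout this paper a tuple has to be corrected on the set on which it is given. We make no claim about flexible stability in the sense of \cite{BL}, where points may be added.

\subsection*{Deleting a point}

All three theorems are proved using one family of almost actions, taken from Becker and Lubotzky \cite{BL}: start with an action on a finite set and delete a single point. The relations then fail in a bounded number of places. Under linear stability, a bounded number of changes must suffice to obtain an action on the smaller set.

This is possible for the group $\bbZ$, since a cycle can be shortened by joining the two neighbours of the deleted point. We show that it is essentially never possible unless the group is virtually free. The \emph{girth} of a $Q$-set is the least word length of a non-trivial element of $Q$ having a fixed point. The \emph{cost} of deleting a point is the least number of points at which the action of the generators has to be changed (Definition \ref{def:repair}).

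\begin{theorem}\label{thm:cost}
Let $Q$ be a finitely generated group which is not virtually free. For every $K$ there is an $\ell$ such that deleting any point from any finite $Q$-set of girth at least $\ell$ has cost greater than $K$.
\end{theorem}

The proof is sketched at the end of \S\ref{sec:punctured}.

\section{Stability rates and sofic quotients}
\label{sec:rates}

Fix a finite set $S$. Let $F$ be the free group on $S$ and write $S^{\pm}=S\cup S^{-1}$. An \emph{assignment} is a homomorphism $\rho:F\to\Sym(X)$, where $X$ is a non-empty finite set. We use the normalized Hamming metric
$$d_X(\sigma,\tau)=\frac{|\{x\in X:\sigma x\ne\tau x\}|}{|X|}$$
on $\Sym(X)$. For a quotient $G$ of $F$ put
$$\dist_G(\rho)=\min_{\rho'}\sum_{s\in S}d_X(\rho(s),\rho'(s)),$$
where $\rho'$ runs over the assignments on $X$ that factor through $G$.

Suppose that $G=\langle S\mid R\rangle$ with $R$ finite. The \emph{defect} of an assignment and the \emph{stability rate} of the presentation are
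$$\df_R(\rho)=\sum_{r\in R}d_X(\rho(r),\id)\quad\text{and}\quad \SR(\delta)=\sup\{\dist_G(\rho):\df_R(\rho)\le\delta\}.$$
We write $\|R\|$ for the sum of the lengths of the words in $R$.

\begin{definition}
The group $G$ is \emph{stable} if $\SR(\delta)\to0$ as $\delta\to0$. It is \emph{linearly stable} if there is a constant $C$ such that $\dist_G(\rho)\le C\df_R(\rho)$ for all assignments $\rho$.
\end{definition}

Neither property depends on the chosen finite presentation \cite[\S2]{BM}. We need the following result, in which the linear rate comes from the last remark of \cite[\S7]{LL}.

\begin{theorem}[Lazarovich--Levit \cite{LL}]\label{thm:LL}
Finitely generated virtually free groups are linearly stable.
\end{theorem}

\subsection*{Two quotients}

Let $\Grf$ denote the largest residually finite quotient of $G$. The groups $G$ and $\Grf$ have the same actions on finite sets, so that $\dist_G=\dist_{\Grf}$.

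A countable group is sofic if and only if it embeds in a metric ultraproduct of finite symmetric groups with their normalized Hamming metrics \cite{ES}. Residually sofic groups are sofic. Hence $G$ has a largest sofic quotient $\Gsof$, and this quotient maps onto $\Grf$. The description by ultraproducts gives the following criterion.

\begin{observation}\label{obs:sofic}
Let $G=\langle S\mid R\rangle$ be finitely presented. A word $w\in F$ is non-trivial in $\Gsof$ if and only if there are assignments $\rho_k:F\to\Sym(X_k)$ with
$$\df_R(\rho_k)\to0\quad\text{and}\quad\inf_k d_{X_k}(\rho_k(w),\id)>0.$$
\end{observation}

The first part of the next lemma is the argument of Glebsky and Rivera \cite{GR} showing that stable sofic groups are residually finite. The second part uses the amplification trick of Elek and Szab\'o \cite{ES}.

\begin{lemma}\label{lem:sofic}
Let $G=\langle S\mid R\rangle$ be finitely presented.
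\begin{enumerate}
\item If $G$ is stable then $\Gsof=\Grf$.
\item If $w\in F$ is trivial in $\Gsof$ then there is a constant $C_w$ such that $d_X(\rho(w),\id)\le C_w\df_R(\rho)$ for every assignment $\rho:F\to\Sym(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w$ be non-trivial in $\Gsof$ and take $\rho_k$ as in Observation \ref{obs:sofic}. Stability provides actions $\rho'_k$ of $G$ with $d_{X_k}(\rho_k(s),\rho_k'(s))\to0$ for each $s\in S$. By bi-invariance of the metric the same holds for the word $w$. So $\rho_k'(w)\ne\id$ for large $k$, and $w$ is non-trivial in $\Grf$.

(2) If there is no such constant then there are assignments $\rho_k$ on sets $X_k$ with
$$a_k:=d_{X_k}(\rho_k(w),\id)>k\df_R(\rho_k).$$
Put $m_k=\lceil1/a_k\rceil\le2/a_k$, and let $\sigma_k$ be the diagonal action of $F$ on the Cartesian power $X_k^{m_k}$. A word moving an $a$-fraction of $X_k$ moves a fraction $1-(1-a)^{m_k}\le m_ka$ of this power. Therefore $\df_R(\sigma_k)\le2/k$, while $\sigma_k(w)$ moves a fraction at least $1-e^{-1}$ of the points. By Observation \ref{obs:sofic} the word $w$ is non-trivial in $\Gsof$.
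\end{proof}

\section{Punctured actions}
\label{sec:punctured}

Let $Q$ be an infinite quotient of $F$, with the word length given by $S$. A \emph{pointed $Q$-set} is a pair $(X,o)$, where $X$ is a finite $Q$-set with at least two points and $o\in X$. We always write $Y=X\setminus\{o\}$.

\begin{definition}\label{def:repair}
A \emph{repair} of $(X,o)$ is an action $(g,y)\mapsto g*y$ of the group $Q$ on $Y$. Its \emph{exceptional set} is
$$B=\{o\}\cup\{y\in Y: s*y\ne sy\text{ for some }s\in S^{\pm}\}.$$
The least size of the exceptional set of a repair is denoted $\cost(X,o)$.
\end{definition}

\begin{observation}\label{obs:local}
For every repair, every $y\in Y$ and every $s\in S^{\pm}$ we have $s*y\in B\cup\{sy\}$. Indeed, if $y'=s*y$ is not in $B$ then $y=s^{-1}*y'=s^{-1}y'$.
\end{observation}

The \emph{punctured assignment} $\rho_{X,o}:F\to\Sym(Y)$ is obtained by skipping the point $o$ in the cycle decomposition of each generator. Thus for all $s\in S^{\pm}$
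$$\rho_{X,o}(s)y=\begin{cases}sy&\text{if }sy\ne o,\\ so&\text{if }sy=o.\end{cases}$$

\begin{lemma}\label{lem:punctured}
Let $(X,o)$ be a pointed $Q$-set.
\begin{enumerate}
\item If $R\subset F$ is a finite set of words that are trivial in $Q$ then $\df_R(\rho_{X,o})\le\|R\|/|Y|$.
\item $\cost(X,o)\le1+2|S|+2|Y|\dist_Q(\rho_{X,o})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $r\in R$. The path spelled by $r$ in $X$ starting at a point $y\in Y$ is closed. If it avoids $o$ then $\rho_{X,o}(r)y=y$. For each $j$, exactly one starting point in $X$ arrives at $o$ after $j$ steps. So the number of points moved by $\rho_{X,o}(r)$ is at most the length of $r$.

(2) Let $*$ be an action of $Q$ on $Y$ closest to $\rho_{X,o}$. Two permutations are at the same Hamming distance as their inverses. Hence there are $2|Y|\dist_Q(\rho_{X,o})$ pairs $(s,y)\in S^{\pm}\times Y$ with $s*y\ne\rho_{X,o}(s)y$. There are at most $2|S|$ pairs with $\rho_{X,o}(s)y\ne sy$. Every exceptional point other than $o$ belongs to a pair of one of these two kinds.
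\end{proof}

To translate costs into rates we use two functions. Let $\kappa_Q(\ell)$ be the infimum of $\cost(X,o)$ over all pointed $Q$-sets of girth at least $\ell$. For $t\ge1$ let $\gamma_Q(t)$ be the largest girth of a non-empty $Q$-set with at most $t$ points. This number is finite as $Q$ is infinite. If $Q$ is residually finite then $\gamma_Q(t)\to\infty$ as $t\to\infty$.

\begin{lemma}\label{lem:rate}
Let $G=\langle S\mid R\rangle$ be finitely presented and assume that $Q=\Grf$ is infinite. For all $0<\delta\le1$
$$\frac{\SR(\delta)}{\delta}\ge\frac{\kappa_Q(\gamma_Q(1/\delta))-1-2|S|}{2\|R\|+4}.$$
\end{lemma}

\begin{proof}
Take a $Q$-set of girth $\gamma_Q(1/\delta)$ with at most $1/\delta$ points. A disjoint union $X$ of suitably many copies of it has the same girth and satisfies
$$(\|R\|+1)/\delta\le|X|-1\le(\|R\|+2)/\delta.$$
Choose any $o\in X$. By Lemma \ref{lem:punctured}(1) we have $\df_R(\rho_{X,o})\le\delta$. Since $\dist_G=\dist_Q$, the required inequality follows from Lemma \ref{lem:punctured}(2).
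\end{proof}

\subsection*{Plan of the argument}

Theorem \ref{thm:cost} asserts that $\kappa_Q(\ell)\to\infty$ unless $Q$ is virtually free. Suppose that $\kappa_Q$ is bounded. In \S\ref{sec:limit} we pass to a limit around the exceptional points of a sequence of repairs. This produces a free $Q$-set $Z$ and a second action of $Q$ on $Z$ minus a point, such that each generator acts in the same way in both at all but finitely many points.

In \S\ref{sec:trees} we consider the diagonal in the product of these two $Q$-sets. It is almost invariant, so by a theorem of Dicks and Dunwoody its finite modifications are the vertices of a $Q$-tree. A vertex with infinite stabilizer would be the graph of an injection $Z\to Z$ which moves finitely many points and is not onto. No such map exists. So all vertex stabilizers are finite and $Q$ is virtually free.

Theorem \ref{thm:main} is deduced in \S\ref{sec:main}. In \S\ref{sec:gap} we bound $\kappa_Q$ from below by a linear function when $Q$ is finitely presented, which gives Theorem \ref{thm:gap}. Testers are treated in \S\ref{sec:testers}.

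\section{From finite actions to free actions}
\label{sec:limit}

The exceptional points of a repair need not be close to the deleted point or to each other. For this reason the limit below may have several orbits.

\begin{proposition}\label{prop:limit}
Assume that there are pointed $Q$-sets $(X_k,o_k)$ of bounded cost with $\girth(X_k)\to\infty$. Then there exist a free $Q$-set $Z$, a point $z_0\in Z$ and an action $*$ of $Q$ on $Z\setminus\{z_0\}$ such that $s*z=sz$ for all $s\in S^{\pm}$ and all but finitely many $z$.
\end{proposition}

\begin{proof}
Choose repairs $*_k$ with exceptional sets $B_k$ of bounded size. After passing to a subsequence we may write $B_k=\{b_{k,1},\dots,b_{k,p}\}$, where $p$ is independent of $k$ and $b_{k,1}=o_k$. After passing to a further subsequence, each pair of indices $(i,j)$ satisfies one of the following:
\begin{enumerate}
\item[(a)] there is an element $g\in Q$ with $gb_{k,i}=b_{k,j}$ for all $k$, or
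\item[(b)] for every $g\in Q$ we have $gb_{k,i}\ne b_{k,j}$ for all sufficiently large $k$.
\end{enumerate}
Condition (a) defines an equivalence relation on the indices. Let $I$ be a set of representatives containing the index $1$. Consider the free $Q$-set $Z=Q\times I$, the point $z_0=(1,1)$ and the equivariant maps
$$\pi_k:Z\to X_k,\qquad\pi_k(g,i)=gb_{k,i}.$$
These maps separate points in the sense that
\begin{equation}\label{eq:separate}
z\ne z'\quad\Longrightarrow\quad\pi_k(z)\ne\pi_k(z')\ \text{ for all sufficiently large }k.
\end{equation}
For points in different orbits this is (b). For points in the same orbit it holds because the girths tend to infinity.

By (a) there is a finite set $D\subset Z$ containing $z_0$ with $\pi_k(D)=B_k$ for all $k$. We define $s*z$ for $s\in S^{\pm}$ and $z\ne z_0$ so that
\begin{equation}\label{eq:intertwine}
\pi_k(s*z)=s*_k\pi_k(z)\quad\text{for all sufficiently large }k.
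\end{equation}
The right-hand side makes sense, as $\pi_k(z)\ne o_k$ for large $k$ by \eqref{eq:separate}.

If $z\notin D$ put $s*z=sz$. Then \eqref{eq:intertwine} holds since $\pi_k(z)\notin B_k$ for large $k$. If $z\in D\setminus\{z_0\}$ then $s*_k\pi_k(z)$ lies in $\pi_k(D\cup\{sz\})$ by Observation \ref{obs:local}. Along a subsequence it is the image of one fixed point of the finite set $D\cup\{sz\}$, and we let $s*z$ be this point. Only finitely many pairs $(s,z)$ require passing to a subsequence.

The right-hand side of \eqref{eq:intertwine} is different from $o_k=\pi_k(z_0)$. So each $s\in S^{\pm}$ maps $Z\setminus\{z_0\}$ to itself. For a word $w$ in the letters $S^{\pm}$, not necessarily reduced, define $w*z$ by composing these maps. Induction on the length of $w$ gives $\pi_k(w*z)=w*_k\pi_k(z)$ for large $k$. If $w$ is trivial in $Q$ then this point is $\pi_k(z)$, and therefore $w*z=z$ by \eqref{eq:separate}. So $*$ is an action of $Q$. It agrees with the free action on $S^{\pm}\times(Z\setminus D)$.
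\end{proof}

\section{From free actions to trees}
\label{sec:trees}

Actions considered up to finite modifications are the subject of Cornulier's theory of near actions \cite{Co}, where finite perturbations of one-ended actions are shown to be rigid. The group $\Grf$ is only known to be finitely generated, so we cannot use accessibility to reduce to one-ended groups. We use the Almost Stability Theorem instead.

Two subsets of a set are \emph{almost equal} if their symmetric difference is finite. The following is \cite[Theorem III.8.5]{DD}, stated for functions with two values.

\begin{theorem}[Dicks--Dunwoody]\label{thm:AST}
Let a group $Q$ act on a set $E$ with finite stabilizers. Let $\Delta\subset E$ be almost equal to $g\Delta$ for every $g\in Q$, and let $V$ be the $Q$-set of all subsets of $E$ almost equal to $\Delta$. Then $V$ is the vertex set of a $Q$-tree with finite edge stabilizers.
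\end{theorem}

\begin{proposition}\label{prop:tree}
Let $Z$ be a free $Q$-set and let $z_0\in Z$. Assume that $Q$ has an action $*$ on $Z'=Z\setminus\{z_0\}$ with $s*z=sz$ for all $s\in S^{\pm}$ and all but finitely many $z$. Then $Q$ is virtually free.
\end{proposition}

\begin{proof}
Let $Q$ act on $E=Z\times Z'$ by $g(z,z')=(gz,g*z')$. This action is free, since it is free in the first coordinate. Let
$$\Delta=\{(z,z):z\in Z'\}\subset E.$$
The set $s\Delta\setminus\Delta$ is finite for every $s\in S^{\pm}$ by assumption, and hence so is $\Delta\setminus s\Delta=s(s^{-1}\Delta\setminus\Delta)$. Since $S$ generates $Q$, the set $\Delta$ is almost equal to all of its translates. Let $T$ be the $Q$-tree given by Theorem \ref{thm:AST}.

We claim that the vertex stabilizers of $T$ are finite. Suppose that a set $\Delta'\subset E$ is almost equal to $\Delta$ and is invariant under an infinite subgroup $H\le Q$. All $H$-orbits in $Z$ are infinite. In particular every finite $H$-invariant subset of $Z$ is empty. We apply this remark twice.

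First consider the set of points $z\in Z$ for which the number of $z'\in Z'$ with $(z,z')\in\Delta'$ is different from one. It is finite and $H$-invariant, hence empty. So $\Delta'$ is the graph of a map $\varphi:Z\to Z'$. This map satisfies $\varphi(hz)=h*\varphi(z)$ for all $h\in H$, and it is the identity outside some finite set $W\subset Z$ containing $z_0$.

Next consider the set of points $z\in Z$ such that $\varphi(z)$ has more than one preimage. It is $H$-invariant and is contained in $W\cup\varphi(W)$, so it is empty as well. Thus $\varphi$ is injective.

An injective map which is the identity outside $W$ maps $W$ into itself, and therefore onto itself. This is impossible, because $z_0\in W$ is not in the image of $\varphi$. The claim follows.

Choose a vertex $v$ of $T$ and a finite subtree containing $v$ and all $sv$ with $s\in S$. The translates of this subtree form an invariant subtree with finitely many orbits of vertices and edges. So $Q$ is the fundamental group of a finite graph of finite groups, and such groups are virtually free \cite[II.2.6]{Se}.
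\end{proof}

\section{Proof of the classification}
\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:cost}]
The group $Q$ is infinite, since finite groups are virtually free. If the conclusion fails for some $K$ then there are pointed $Q$-sets of cost at most $K$ and of arbitrarily large girth. Propositions \ref{prop:limit} and \ref{prop:tree} then show that $Q$ is virtually free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G=\langle S\mid R\rangle$ be finitely presented.

Assume that $\Gsof$ is virtually free. Then it has a finite presentation $\langle S\mid R'\rangle$ on the same generators. Every action of $\Gsof$ is an action of $G$. By Theorem \ref{thm:LL} and Lemma \ref{lem:sofic}(2) there is a constant $C$ such that every assignment $\rho$ satisfies
$$\dist_G(\rho)\le\dist_{\Gsof}(\rho)\le C\df_{R'}(\rho)\le C\Big(\sum_{w\in R'}C_w\Big)\df_R(\rho).$$
So $G$ is linearly stable.

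Assume now that $\Gsof$ is not virtually free. We show that $\SR(\delta)/\delta\to\infty$, which in particular rules out linear stability. If $G$ is not stable then the monotone function $\SR$ is bounded away from zero and we are done. If $G$ is stable then $Q=\Grf$ coincides with $\Gsof$ by Lemma \ref{lem:sofic}(1). So $Q$ is residually finite and is not virtually free. Residual finiteness gives $\gamma_Q(1/\delta)\to\infty$ as $\delta\to0$, and Theorem \ref{thm:cost} gives $\kappa_Q(\ell)\to\infty$ as $\ell\to\infty$. Lemma \ref{lem:rate} completes the proof.
\end{proof}

\section{A logarithmic gap}
\label{sec:gap}

The limit in \S\ref{sec:limit} gives no estimate for the cost. For finitely presented groups there is a direct argument that does.

\begin{theorem}\label{thm:girth bound}
Let $G$ be a finitely presented residually finite group which is not virtually free. There is a constant $c>0$ such that $\SR(\delta)\ge c\,\delta\,\gamma_G(1/\delta)$ for all sufficiently small $\delta>0$.
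\end{theorem}

The proof is a finitary version of the rigidity of one-ended actions mentioned in \S\ref{sec:trees}.

\subsection*{Sparse subsets of one-ended groups}

Let $H$ be a one-ended group with a finite presentation on a generating set $T$, all of whose relators have length at most $L\ge1$. We work in the Cayley graph with an edge joining $h$ to $th$ for all $h\in H$ and $t\in T$. For a finite set $U\subset H$ let $U^{\infty}$ be the unique infinite component of $H\setminus U$.

The \emph{clusters} of a subset $D\subset H$ are the connected components of its $L$-neighbourhood. Call $D$ \emph{sparse} if its clusters have uniformly bounded diameter. In that case put
$$O(D)=\bigcap_{U\text{ a cluster of }D}U^{\infty},$$
with $O(\emptyset)=H$. The set $O(D)$ is disjoint from $D$. If $D'\subset D$ then $D'$ is sparse and $O(D)\subset O(D')$.

The parity argument in the next lemma is familiar from the study of cutsets in finitely presented groups \cite{BB,Ti}.

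\begin{lemma}\label{lem:sparse}
Let $D\subset H$ be sparse.
\begin{enumerate}
\item The set $O(D)$ is non-empty.
\item Let $f$ be a function on $H$ taking equal values at the two ends of every edge that has an end outside $D$. Then $f$ is constant on $O(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $D$ is non-empty. There are finitely many clusters up to translation, so we may choose a cluster $U$ for which the finite set $H\setminus U^{\infty}$ has the largest size. Let $h\in U^{\infty}$ be adjacent to $U$. Then $h$ belongs to no cluster.

Suppose that $h\notin U_1^{\infty}$ for some other cluster $U_1$. The set $U\cup\{h\}$ is connected and is disjoint from $U_1$, so it lies in a finite component of $H\setminus U_1$. Therefore $U_1^{\infty}$ is an infinite connected set disjoint from $U$, and $U_1^{\infty}\subset U^{\infty}\setminus\{h\}$. This contradicts the choice of $U$. So $h\in O(D)$.

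(2) Let $h,h'\in O(D)$. Let $C$ be the set of edges with exactly one end in $f^{-1}(f(h))$. Both ends of such an edge lie in $D$. Hence $C$ is the disjoint union of the sets $C_U$, where $C_U$ consists of the edges of $C$ contained in the cluster $U$.

A relator loop crossing $C_U$ passes through a point of $D\cap U$, and so stays inside $U$. It therefore crosses $C_U$ as many times as it crosses $C$, and this number is even. Relator loops generate the first homology of the Cayley graph. It follows that every closed path crosses $C_U$ an even number of times.

Fix a path from $h$ to $h'$. For each cluster $U$ it can be closed up by a path in $U^{\infty}$, which does not cross $C_U$. So the fixed path crosses each $C_U$, and hence $C$, an even number of times. This means that $f(h')=f(h)$.
\end{proof}

\subsection*{A linear lower bound on the cost}

\begin{proposition}\label{prop:linear cost}
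Assume that $Q$ has a finitely presented one-ended subgroup $H$. There is a constant $c>0$ such that $\cost(X,o)\ge c\cdot\girth(X)$ for every pointed $Q$-set $(X,o)$.
\end{proposition}

\begin{proof}
Let $T$ and $L$ be as above, and let $m\ge1$ bound the lengths of the elements of $T$ as words in $S^{\pm}$. Consider a repair $*$ of $(X,o)$ with exceptional set $B$. Let $B'$ be the set of points of $X$ that are carried into $B$ by a word of length at most $m$, using the original action. Then
$$k:=|B'|\le(2|S|+1)^m|B|.$$
If $x\notin B'$ and $t\in T^{\pm}$ then $x,tx\in Y$ and $t*x=tx$. It suffices to show that $\girth(X)\le2km(2L+1)$. We assume the opposite inequality and construct an injection $X\to Y$, which is absurd.

For $x\in X$ let $D_x=\{h\in H:hx\in B'\}$. We first check that $D=D_x\cup D_{x'}$ is sparse for all $x,x'\in X$. By the assumption on the girth, the maps $h\mapsto hx$ and $h\mapsto hx'$ are injective on every subset of $H$ of diameter at most $2k(2L+1)$. Such a subset therefore contains at most $2k$ points of $D$. On the other hand, any two points of $D$ in the same cluster are joined by a chain of points of $D$ with steps of length at most $2L+1$. If a cluster contained more than $2k$ points of $D$, then some $2k+1$ of them would form a set of diameter at most $2k(2L+1)$. So each cluster contains at most $2k$ points of $D$, and $D$ is sparse.

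Let $\iota:X\to Y$ be any map which is the identity on $Y$. For $x\in X$ define
$$f_x:H\to Y,\qquad f_x(h)=h^{-1}*\iota(hx).$$
If $h\notin D_x$ and $t\in T^{\pm}$ then
$$f_x(th)=h^{-1}*\big(t^{-1}*(thx)\big)=h^{-1}*(hx)=f_x(h).$$
By Lemma \ref{lem:sparse} the function $f_x$ takes a single value on the non-empty set $O(D_x)$. Denote this value by $\varphi(x)\in Y$.

Suppose that $\varphi(x)=\varphi(x')$. Use Lemma \ref{lem:sparse}(1) to choose
$$h\in O(D_x\cup D_{x'})\subset O(D_x)\cap O(D_{x'}).$$
The points $hx$ and $hx'$ lie in $Y$, and the equality $f_x(h)=f_{x'}(h)$ reads $h^{-1}*(hx)=h^{-1}*(hx')$. Hence $x=x'$. So $\varphi:X\to Y$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:girth bound}]
By Dunwoody's accessibility theorem \cite{Du}, the group $G$ is the fundamental group of a finite graph of groups whose edge groups are finite and whose vertex groups have at most one end. The vertex groups are finitely presented, because $G$ is finitely presented and the edge groups are finite. Since $G$ is not virtually free, some vertex group is infinite and hence one-ended.

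Proposition \ref{prop:linear cost} gives $\kappa_G(\ell)\ge c\ell$ for some $c>0$ and all $\ell$. Since $\gamma_G(1/\delta)\to\infty$, the theorem follows from Lemma \ref{lem:rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Bou-Rabee and Cornulier \cite{BC} proved that for every finitely generated linear group there is a constant $A$ such that, for all $r\ge1$, the ball of radius $r$ injects into a finite quotient of order at most $A^r$. Such a quotient is a $G$-set of girth greater than $r$. So $G$ is residually finite and $\gamma_G(t)\ge c'\log t$ for some $c'>0$ and all large $t$. Now apply Theorem \ref{thm:girth bound}.
\end{proof}

\section{Testing relations between permutations}
\label{sec:testers}

Let $G$ be any quotient of $F$, not necessarily finitely presented. We use the notion of tester from \cite[\S1.3]{BM}, known in computer science as a proximity-oblivious tester with one-sided error.

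\begin{definition}
A \emph{tester} for $G$ is a randomized algorithm which is given a number $n$ and access to an assignment $\rho$ on $[n]=\{1,\dots,n\}$. It asks for at most $q$ values $\rho(s)x$ with $s\in S^{\pm}$ and $x\in[n]$, where $q$ is independent of $n$, and then accepts or rejects. It must accept with probability one if $\rho$ factors through $G$. The tester has \emph{linear detection probability} if there is a constant $c>0$ such that every $\rho$ is rejected with probability at least $c\dist_G(\rho)$.
\end{definition}

The queries may be adaptive, and the algorithm may depend on $n$ in an arbitrary way. Nevertheless, no tester is likely to notice a deleted point.

\begin{lemma}\label{lem:tester}
Fix a tester for $G$ and assume that $Q=\Grf$ is infinite. There is a constant $C$ with the following property. If $(X,o)$ is a pointed $Q$-set of sufficiently large girth and $n=|Y|$, then $\rho_{X,o}$ is rejected with probability at most $C/n$ under some identification of $Y$ with $[n]$.
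\end{lemma}

\begin{proof}
Let $q\ge1$ bound the number of queries. Fix a finite $Q$-set $X_0$ of girth greater than $q$. As $Q$ is infinite, $|X|$ tends to infinity with the girth of $X$. So we may assume that $\girth(X)>q$ and that $n\ge\max\{4q,\,q|X_0|\}$.

Identify $[n]$ with $Y$ by a uniformly random bijection $\lambda:[n]\to Y$ and run the tester. Say that a label in $[n]$ is \emph{seen} once it has occurred in a query or in an answer. Let $W=\{so:s\in S^{\pm}\}\setminus\{o\}$, and call a run \emph{bad} if $\lambda$ maps some seen label into $W$.

\emph{Bad runs are rare.} Call a query \emph{fresh} if it is made at a label not seen before. Condition on the run so far and on the values of $\lambda$ at the labels seen so far. The image of the label of a fresh query is then uniformly distributed over a set of at least $n-2q\ge n/2$ points. In a bad run one of these images is within distance $q$ of $W$ in the Schreier graph of $\rho_{X,o}$. There are at most $2|S|(2|S|+1)^q$ such points. So a run is bad with probability at most $C/n$, where $C=4q|S|(2|S|+1)^q$.

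\emph{Other runs are accepting.} The queries and answers of a run form an edge-labelled graph $\Theta$ on the seen labels, with at most $q$ edges and at most $q$ components. If the run is not bad then $\lambda$ embeds $\Theta$ in the Schreier graph of the $Q$-set $X$. Every simple cycle in $\Theta$ has length at most $q<\girth(X)$, so its label is trivial in $Q$. Hence the same is true for all closed paths in $\Theta$.

It follows that each component of $\Theta$ admits a label-preserving map to the Schreier graph of $X_0$. This map is injective. Indeed, two distinct vertices of the component are joined by a path of length at most $q$ whose label is non-trivial in $Q$, and $\girth(X_0)>q$. So $\Theta$ embeds in the $Q$-set consisting of $q$ copies of $X_0$ and $n-q|X_0|$ fixed points. In other words, some action of $G$ on $[n]$ gives the same answers to all the queries of the run. The tester never rejects this action, so it rejects with probability zero after these queries and answers.

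The probability of rejection, averaged over $\lambda$, is therefore at most $C/n$. The same bound holds for at least one choice of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:testing}]
Let $Q=\Grf$. An assignment factors through $G$ if and only if it factors through $Q$.

If $Q$ is virtually free, choose a finite presentation $Q=\langle S\mid R\rangle$ with $R$ non-empty, allowing the empty word as a relator. Consider the tester that picks $r\in R$ and $x\in[n]$ uniformly at random and accepts if $\rho(r)x=x$. It rejects with probability $\df_R(\rho)/|R|$. By Theorem \ref{thm:LL} it has linear detection probability.

Conversely, assume that some tester has linear detection probability. We may assume that $Q$ is infinite. By Lemma \ref{lem:tester} the quantity $|Y|\dist_Q(\rho_{X,o})$ is bounded over all pointed $Q$-sets of sufficiently large girth. By Lemma \ref{lem:punctured}(2) so is $\cost(X,o)$. Since $Q$ is residually finite, there are pointed $Q$-sets of arbitrarily large girth. Theorem \ref{thm:cost} implies that $Q$ is virtually free.
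\end{proof}

For groups whose finite quotients are very large, the bound of Theorem \ref{thm:girth bound} is weaker than that of Theorem \ref{thm:gap}. We do not know whether this reflects their true rate.

\begin{question}
Does every finitely presented group which is not linearly stable satisfy $\SR(\delta)\ge c\,\delta\log(1/\delta)$ for some $c>0$ and all sufficiently small $\delta$?
\end{question}

\end{document}
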